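\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\allowdisplaybreaks[1]
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}

\title{The topology of the space of Yamabe metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-2em}

\begin{abstract}
A Yamabe metric is a unit-volume metric which minimizes the total scalar
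curvature in its conformal class. On every closed connected manifold of
dimension at least three, we prove that the space of Yamabe metrics,
with the smooth topology, is homeomorphic to the Hilbert space $\ell^2$.
It is thus a contractible topological manifold, although a conformal
class can contain many minimizers and these can be degenerate. The
Yamabe metrics of positive scalar curvature form a space homeomorphic
to the space of all metrics of positive scalar curvature, and the
inclusion is a homotopy equivalence. The main step is a deformation
through Yamabe metrics which immediately turns each of them into the
unique and nondegenerate minimizer of its conformal class.
\end{abstract}

\section{Introduction}\label{introduction}

This paper concerns the global structure of the set of minimizing
solutions of the Yamabe problem, as the conformal class varies. By the
work of Yamabe, Trudinger, Aubin \cite{Aub76} and Schoen \cite{Sch84},
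each class contains such a solution; see \cite{LP87}.

Fix a closed connected smooth manifold $M$ of dimension $n\ge3$, and set
$$
p=\frac{n+2}{n-2},\qquad q=p+1,\qquad c_n=\frac{4(n-1)}{n-2},\qquad
L_g=-c_n\Delta_g+R_g,
$$
where $R_g$ is the scalar curvature and $\Delta_g=\diver\nabla$.
For a function $\Psi$ write
\begin{equation}\label{quotient}
Q_{g,\Psi}(u)=
\frac{\displaystyle\int_M(c_n|\nabla u|_g^2+\Psi u^2)\,dv_g}
{\displaystyle\left(\int_M|u|^q\,dv_g\right)^{2/q}},\qquad
Y[g]=\inf_{0\ne u\in H^1(M)}Q_{g,R_g}(u).
\end{equation}
Let $\cR$ be the space of smooth metrics of volume one, and let $\cC$
be the space of conformal classes. All spaces of metrics carry the
$C^\infty$ topology. The space of \emph{Yamabe metrics} is
$$
\cY=\{g\in\cR: R_g\equiv Y[g]\}.
$$
For $\tau\in[-\infty,\infty)$ put $\cY_\tau=\{g\in\cY:R_g>\tau\}$.

The projection $\cY\to\cC$ is onto, and it is a homeomorphism over the
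classes with $Y\le0$. Over the positive classes it need not be injective.
A long product $S^1\times S^{n-1}$ has a circle of Yamabe metrics
\cite{Sch89}, and the round class has a noncompact family. When two
minimizing branches exchange their order, the Yamabe metric jumps.
Thus $\cY$ is not visibly connected, nor visibly a manifold. We ask
what its topology is, and how its positive part $\cY_0$ compares with
the space $\cP$ of all metrics of positive scalar curvature.

Our first result answers both questions.

\begin{theorem}\label{main-topology}
The space $\cY$ is homeomorphic to $\ell^2$. In particular it is a
contractible topological manifold. The inclusion $\cY_0\subset\cP$ is
a homotopy equivalence, and $\cY_0$ is homeomorphic to $\cP$.
\end{theorem}

Call $g\in\cY$ \emph{strict} if it is the only Yamabe metric in $[g]$
and is a nondegenerate minimizer, that is, $R_g<(n-1)\lambda_1(g)$
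for the first positive eigenvalue of $-\Delta_g$. Let $\cY^*$ be the
set of strict Yamabe metrics, and put $\cY^*_\tau=\cY^*\cap\cY_\tau$.
The local structure of $\cY$ comes from the following deformation.

\begin{theorem}\label{main-deformation}
There is a continuous map $\Theta:\cY\times[0,1]\to\cY$ with
$\Theta_0=\mathrm{id}$ such that, for all $g\in\cY$ and $r>0$,
$$
\Theta_r(g)\in\cY^*,\qquad R_{\Theta_r(g)}<R_g .
$$
\end{theorem}

If $g$ is a Yamabe metric, replacing the potential $R_g$ in
\eqref{quotient} by $R_g-t$ makes the constants the only minimizers.
We produce this change of potential by oscillations of the conformal
class, with frequency $\lambda$ and amplitude $\sqrt t/\lambda$.
Continuity in $C^\infty$ forces $\lambda$ to grow more slowly than
every power of $1/t$, so the amplitude is much larger than the gain
$t$. We show that the change in the metric is nevertheless $o(t)$ in
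a negative norm, and that competing minimizers have enough
derivatives to be tested against it. Near the round sphere these
competitors can concentrate. There we prove that their scale is
larger than every positive power of $t$.

The global structure is described by a Sobolev constant. For $g\in\cR$
define
\begin{equation}\label{kappa}
\kappa(g)=\sup\bigl\{\tau:\ c_n\|\nabla u\|_2^2\ge
\tau\bigl(\|u\|_q^2-\|u\|_2^2\bigr)\text{ for all }u\in H^1(M)\bigr\}.
\end{equation}
This function is positive and continuous under uniform convergence of
metrics, by Lemma~\ref{kappa-continuity}. Hence
$$
\cR_\tau=\{g\in\cR: R_g>\tau\text{ on }M,\ \kappa(g)>\tau\}
$$
is open in $\cR$, and the second condition is automatic for $\tau\le0$.

\begin{theorem}\label{main-levels}
For every $\tau\in[-\infty,\infty)$ the inclusions
$\cY^*_\tau\subset\cY_\tau\subset\cR_\tau$ are homotopy equivalences.
For $\tau\in\mathbb R$, a metric $g\in\cR$ is a uniform limit of
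Yamabe metrics whose scalar curvatures tend to $\tau$ if and only if
$R_g\ge\tau$ and $\kappa(g)\ge\tau$.
\end{theorem}

\begin{corollary}\label{main-corollary}
The conformal classes with a unique and nondegenerate Yamabe metric
form a contractible open subset of $\cC$. If $M$ is an orientable
three-manifold which admits positive scalar curvature, then $\cY_0$
is homeomorphic to $\ell^2$.
\end{corollary}

When $M$ admits no metric of positive scalar curvature, $\cY$ is
homeomorphic to $\cC$ by uniqueness. On any $M$, Lohkamp \cite{Loh92}
proved that the metrics of negative scalar curvature form a
contractible space. The earlier results on the positive part of $\cY$
are local or generic. Koiso \cite{Koi79} showed that the metrics of
constant scalar curvature form a manifold near a nondegenerate one.
B\"ohm, Wang and Ziller \cite{BWZ04} showed that they are minimizers
near a nonround Einstein metric. Anderson \cite{And05} proved that a
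generic conformal class has a unique Yamabe metric, and generic
nondegeneracy is treated in \cite{ENS22}. Generic uniqueness does not
say that a \emph{given} minimizer is a limit of unique ones, or that
two minimizers can be joined by a path. To our knowledge, the
connectedness of $\cY$ was not known for any manifold admitting
positive scalar curvature, including $S^3$. Much more is known about
$\cP$; see \cite{BK19,BERW17}, and \cite{AFH26} for spectral variants.
Theorem~\ref{main-topology} transfers the results on the topology of
$\cP$ to $\cY_0$.

Several ingredients have earlier sources. Lohkamp \cite{Loh99} showed
that scalar curvature can be lowered in an approximately prescribed
way by a uniformly small change of metric. A proof by convex
integration is given in \cite{ART25}, and our oscillations are of the
kind introduced by Nash \cite{Nas54}. Kato \cite{Kat94} recognized
Yamabe metrics by comparing Dirichlet integrals with those of a known
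minimizer. The continuity of $\kappa$ uses the perturbation argument of
Holley and Stroock \cite{HS87}. Infinite-dimensional topology was used
to identify spaces of nonnegatively curved surfaces in \cite{BB18}.

We write $Y_S$ for the Yamabe constant of the round sphere. We use the
solution of the Yamabe problem in the following form
\cite{Aub76,Sch84,Oba71,LP87}. One has $Y[g]\le Y_S$, and a Yamabe
metric with $R_g=Y_S$ is isometric to a round sphere. If
$\inf Q_{g,\Psi}<Y_S$, then normalized minimizing sequences are
precompact in $H^1$, and there is a smooth positive minimizer.
Unless another metric is indicated, integrals use $dv_g$.
Constants are locally uniform in $g$. Our parameter spaces are
metrizable, so a threshold which is locally uniform can be chosen to
be a continuous function, by a partition of unity.

Section~\ref{sobolev-section} characterizes $\cY$ and $\cY^*$ in terms
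of $\kappa$. Section~\ref{oscillation-section} constructs the
oscillations, and Section~\ref{deformation-section} uses them to prove
Theorem~\ref{main-deformation}. The homotopy type is found in
Section~\ref{homotopy-section} and the topological type in
Section~\ref{hilbert-section}.

\section{The Sobolev constant and strict minimizers}\label{sobolev-section}

For $r>0$ put
$$
\Phi_r(z)=\frac2q\,r^{2-q}|z|^q+\Bigl(1-\frac2q\Bigr)r^2-z^2,
\qquad \Phi=\Phi_1 .
$$
The weighted arithmetic--geometric mean inequality gives $\Phi_r\ge0$.
For $g\in\cR$ and $u\ne0$ it also gives
\begin{equation}\label{entropy}
\|u\|_q^2-\|u\|_2^2=\min_{r>0}\int_M\Phi_r(u),
\end{equation}
with the minimum attained at $r=\|u\|_q$. The only zero of $\Phi$ on
$[0,\infty)$ is a nondegenerate minimum at one. Therefore
\begin{equation}\label{phi-bounds}
C^{-1}(z-1)^2\le\Phi(z)\le C\bigl((z-1)^2+|z-1|^q\bigr)\qquad(z\ge0).
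\end{equation}

\begin{lemma}\label{kappa-continuity}
For $g\in\cR$ one has $0<\kappa(g)\le(n-1)\lambda_1(g)$. If
$g'\in\cR$ and $e^{-\delta}g\le g'\le e^\delta g$, then
$|\log\kappa(g')-\log\kappa(g)|\le(n+1)\delta$.
\end{lemma}

\begin{proof}
In \eqref{kappa} it suffices to consider $u\ge0$ with mean one.
If $\|u-1\|_q\le1$, then \eqref{entropy} and \eqref{phi-bounds} give
$\|u\|_q^2-\|u\|_2^2\le C\|u-1\|_q^2$. Otherwise
$\|u\|_q^2\le4\|u-1\|_q^2$. The Poincar\'e--Sobolev inequality now
proves $\kappa>0$. Testing with $1+\epsilon\psi$, where $\psi$ is a
first eigenfunction, gives $\kappa\le c_n\lambda_1/(q-2)=(n-1)\lambda_1$.

Replacing $g$ by $g'$ changes the Dirichlet integral by a factor at
most $e^{(1+n/2)\delta}$. Since $\Phi_r\ge0$, it changes the right
side of \eqref{entropy} by a factor at most $e^{n\delta/2}$.
\end{proof}

If $\tau\le\kappa(g)$ and $\|u\|_q=1$, then $\|u\|_2\le1$, and
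\eqref{kappa} gives
\begin{equation}\label{gap}
Q_{g,\tau}(u)-\tau=c_n\|\nabla u\|_2^2-\tau\int_M\Phi(u)
\ge\Bigl(1-\frac{\max\{\tau,0\}}{\kappa(g)}\Bigr)c_n\|\nabla u\|_2^2 .
\end{equation}

We identify symmetric two-tensors with endomorphisms by means of the
metric and write $ge^H=g(e^H\cdot,\cdot)$. For a fixed $g$, the map
$H\mapsto[ge^H]$ identifies the Fr\'echet space of smooth trace-free
symmetric tensors with $\cC$.

\begin{lemma}\label{characterization}
Let $g\in\cR$ have constant scalar curvature $\tau$. Then $g\in\cY$
if and only if $\tau\le\kappa(g)$, and $g\in\cY^*$ if and only if
$\tau<\kappa(g)$. The set $\cY$ is closed in $\cR$. The projection
maps $\cY^*$ homeomorphically onto an open subset of $\cC$.
\end{lemma}

\begin{proof}
The first equivalence restates \eqref{kappa}. Closedness follows from
the continuity of $\kappa$. If $\tau<\kappa(g)$, then \eqref{gap}
gives uniqueness and Lemma~\ref{kappa-continuity} gives nondegeneracy.

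Conversely, suppose that $g$ is strict and $\tau=\kappa(g)$. There are
$u_j\ge0$ with $\|u_j\|_q=1$ and
$$
Q_{g,\tau}(u_j)-\tau<\frac1j\int_M\Phi(u_j)\le\frac1j .
$$
Uniqueness excludes the round sphere. Hence $\tau<Y_S$ and $u_j\to1$
in $H^1$. By nondegeneracy, the left side is at least
$C^{-1}\|u_j-1\|_{H^1}^2$ for large $j$. This contradicts the upper
bound in \eqref{phi-bounds}.

At a strict metric, linearize the equations $L_gu=\tau u^p$ and
$\int_Mu^q=1$ in $(u,\tau)$. The resulting operator
$$
(\varphi,\dot\tau)\longmapsto
\Bigl(-c_n\Delta_g\varphi-(p-1)\tau\varphi-\dot\tau,\ q\int_M\varphi\Bigr)
$$
is invertible, since $(p-1)\tau<c_n\lambda_1$. The implicit function
theorem and elliptic regularity give a unit-volume metric of constant
scalar curvature in each nearby class, depending continuously on the
class in $C^\infty$. The inequality $\tau<\kappa$ persists, so these
metrics are strict. They give a continuous local inverse of the
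projection, which is injective on $\cY^*$.
\end{proof}

\section{Oscillations and scalar curvature}\label{oscillation-section}

If $H$ is symmetric and trace-free, then $\gamma=ge^H$ has the same
volume element as $g$. The tensor $\Gamma=\nabla^\gamma-\nabla^g$
therefore satisfies $\Gamma^k_{ki}=0$ and
$\gamma^{ij}\Gamma^k_{ij}=-\nabla_i\gamma^{ik}$, where $\nabla=\nabla^g$.
Contracting the formula for the difference of the Ricci tensors gives
\begin{equation}\label{curvature-formula}
R_\gamma=\gamma^{ij}(\Ric_g)_{ij}-\nabla_i\nabla_j\gamma^{ij}
+\gamma^{ij}\Gamma^k_{il}\Gamma^l_{jk}.
\end{equation}
For bounded $H$, the Christoffel formula gives
\begin{equation}\label{quadratic-term}
\gamma^{ij}\Gamma^k_{il}\Gamma^l_{jk}
=-\tfrac14|\nabla H|^2+\tfrac12\nabla_lH_{ik}\nabla_kH_{il}
+O(|H||\nabla H|^2).
\end{equation}

Fix a finite atlas $(x^1_\alpha,\ldots,x^n_\alpha)$ and smooth
functions $\chi_\alpha$, compactly supported in the charts, with
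$\sum\chi_\alpha^2=1$. Put $f_\alpha=N_\alpha x^1_\alpha$. Choosing the
constants $N_\alpha>0$ successively large, we arrange that
\begin{equation}\label{nonresonance}
df_\alpha\pm df_\beta\ne0\quad\text{on }
\supp\chi_\alpha\cap\supp\chi_\beta\qquad(\alpha\ne\beta).
\end{equation}
Given $g$, let $e^1_\alpha,e^2_\alpha,e^3_\alpha$ be the Gram--Schmidt
orthonormalization of $dx^1_\alpha,dx^2_\alpha,dx^3_\alpha$, and set
$$
T_\alpha=\frac{\sqrt2\,\chi_\alpha}{|df_\alpha|_g}\,
(e^2_\alpha+ie^3_\alpha)\otimes(e^2_\alpha+ie^3_\alpha).
$$
These tensors depend continuously on $g$. For all real $\vartheta$
they satisfy
\begin{equation}\label{polarization}
\tr T_\alpha=0,\qquad T_\alpha(\nabla f_\alpha,\cdot)=0,\qquad
|df_\alpha|^2\,|\re(e^{i\vartheta}T_\alpha)|^2=4\chi_\alpha^2 .
\end{equation}
For a smooth function $a$ and $\lambda\ge1$ define
\beg{equation}\label{oscillation}
H=\frac a\lambda\sum_\alpha\re(e^{i\lambda f_\alpha}T_\alpha),\qquad
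\gamma(g,a,\lambda)=ge^H .
\end{equation}
We allow complex $a$. In that case $R_\gamma$ is defined by
\eqref{curvature-formula}, we put
$\Delta_\gamma=\nabla_i(\gamma^{ij}\nabla_j)$, and contractions are
extended bilinearly. Write $|a|_m=\|a\|_{C^m}$.

\begin{lemma}\label{expansion}
Suppose that $|a|_2$ is bounded. Then $\gamma=\gamma(g,a,\lambda)$
satisfies
$$
R_\gamma=R_g-a^2+E,\qquad E=E_1+E_2,\qquad \|E\|_\infty\le C|a|_2 .
$$
For every integer $m\ge0$, every function $\psi$ and every
two-tensor $\xi$,
\begin{gather}
\|H\|_{C^m}\le C_m\lambda^{m-1}|a|_m,\qquad
\Bigl|\int_M\langle H,\xi\rangle\Bigr|
\le C_m\lambda^{-m-1}|a|_m\|\xi\|_{C^m},\label{H-bounds}\\
\Bigl|\int_ME_1\psi\Bigr|\le C_m\lambda^{-m}|a|_{m+2}\|\psi\|_{W^{m,1}},
\qquad
\Bigl|\int_ME_2\psi\Bigr|\le C\lambda^{-1}|a|_2^2\|\psi\|_{W^{1,1}}.
\label{E-bounds}
\end{gather}
Moreover, $\int_M|\nabla H|^2=4\int_Ma^2+O(\lambda^{-1}|a|_2^2)$.
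\end{lemma}

\begin{proof}
The phases $f_\alpha$ have no critical points, so each integration by
parts against $e^{\pm i\lambda f_\alpha}$ gains a factor
$\lambda^{-1}$. This and direct differentiation prove \eqref{H-bounds}.

Let $E_1=\diver\diver H-\langle\Ric_g,H\rangle$ be the part of
\eqref{curvature-formula} which is linear in $H$. The term in which
both derivatives fall on an exponential vanishes by
\eqref{polarization}. Thus $E_1$ is a sum of the exponentials
$e^{\pm i\lambda f_\alpha}$, with coefficients supported in
$\supp\chi_\alpha$ and bounded in $C^m$ by $C_m|a|_{m+2}$. This gives
the estimates for $E_1$.

The tensor $B=e^{-H}-1+H$ satisfies
$|\nabla^kB|\le C\lambda^{k-2}|a|_2^2$ for $k=0,1,2$. Its contribution
$\langle\Ric_g,B\rangle-\diver\diver B$ obeys the estimates for $E_2$.
In \eqref{quadratic-term} substitute
$$
\nabla H=a\sum_\alpha df_\alpha\otimes
\re(ie^{i\lambda f_\alpha}T_\alpha)+O(\lambda^{-1}|a|_1).
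$$
By \eqref{polarization}, the products with equal chart indices
contribute $4a^2$ to $|\nabla H|^2$ and zero to
$\nabla_lH_{ik}\nabla_kH_{il}$. The other products have phases
$\lambda(\pm f_\alpha\pm f_\beta)$. One integration by parts, using
\eqref{nonresonance}, shows that they also obey the estimates for $E_2$.
\end{proof}

At high frequency, the conformal Laplacian of $\gamma$ therefore behaves
like that of $g$ with the potential $R_g-a^2$.

\begin{proposition}\label{high-frequency}
Let $g_j\to g$ in $\cR$, let $a_j\to a$ in $C^\infty(M,\mathbb R)$,
and let $\lambda_j\to\infty$. Put $\gamma_j=\gamma(g_j,a_j,\lambda_j)$,
and let $E^{(j)}$ be the corresponding error in Lemma~\ref{expansion}.
\begin{enumerate}
\item[\rm(i)] Define $w_j$ by
$(-c_n\Delta_{\gamma_j}+1)(w_j-1)=-E^{(j)}$. Then $w_j\to1$ and
$L_{\gamma_j}w_j\to R_g-a^2$ uniformly.
\item[\rm(ii)] Suppose that $R_g-a^2$ is a constant $\tau<\kappa(g)$.
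For large $j$ the class $[\gamma_j]$ contains a strict Yamabe metric
$u_j^{4/(n-2)}\gamma_j$. Moreover $u_j\to1$ and
$L_{\gamma_j}u_j\to\tau$ uniformly.
\end{enumerate}
\end{proposition}

\begin{proof}
The metrics $\gamma_j$ converge uniformly to $g$, are bounded in $C^1$,
and have bounded scalar curvature. The errors $E^{(j)}$ are bounded
and tend to zero in $H^{-1}$. Hence $w_j-1$ is bounded in $W^{2,2n}$
and tends to zero in $H^1$, so it tends to zero uniformly. The identity
$$
L_{\gamma_j}w_j=R_{g_j}-a_j^2+(R_{\gamma_j}-1)(w_j-1)
$$
proves (i).

For (ii), apply \eqref{E-bounds} with $m=1$ and $\psi=u^2$. The
quadratic forms of $L_{\gamma_j}$ and $-c_n\Delta_g+\tau$ then differ
by $o(1)\|u\|_{H^1}^2$, uniformly in $u$. Choose any Yamabe metric
$u_j^{4/(n-2)}\gamma_j$. The functions $u_j$ are bounded in $H^1$,
and they form a minimizing sequence for $Q_{g,\tau}$. By \eqref{gap},
$Y[\gamma_j]\to\tau$ and $u_j\to1$ in $H^1$.

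In the equation
$$
-c_n\Delta_{\gamma_j}u_j=(Y[\gamma_j]u_j^{p-1}-R_{\gamma_j})u_j,
$$
the coefficient on the right consequently has uniformly small
$L^{n/2}$ norm on small balls. Moser iteration bounds $u_j$ in every
$L^k$ with $k<\infty$. The $W^{2,2n}$ estimate then gives $u_j\to1$
uniformly. By Lemma~\ref{kappa-continuity},
$\kappa(u_j^{4/(n-2)}\gamma_j)\to\kappa(g)>\tau$.
Lemma~\ref{characterization} shows that these metrics are eventually
strict.
\end{proof}

\section{Deformation to strict minimizers}\label{deformation-section}

Proposition~\ref{high-frequency} needs a gap between $\tau$ and
$\kappa(g)$, and it gives no control of higher derivatives. We now
treat Yamabe metrics with no such gap. Throughout this section,
$$
g\in\cY,\qquad \tau=R_g,\qquad \sigma\ge2,\qquad \lambda\ge1,\qquad
t=\lambda^{-2\sigma}.
$$
Constants, thresholds and limits as $\lambda\to\infty$ are locally
uniform in $(g,\sigma)$. We abbreviate the H\"older space $C^{s,1/8}$
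to $C^{s+}$.

\begin{proposition}\label{strict-family}
For large $\lambda$ there is a strict Yamabe metric
$\hat g=\hat g(g,\sigma,\lambda)$, continuous in its three arguments,
with $R_{\hat g}=\tau-t+O(t\lambda^{-1/4})$. For integers $s$ and $m$,
as $\lambda\to\infty$,
\begin{equation}\label{two-norms}
\|\hat g-g\|_{C^{s+}}\longrightarrow0\quad(2\le s\le\sigma+\tfrac34),
\qquad
\|\hat g\|_{C^m}\longrightarrow\infty\quad(m\ge\sigma+2).
\end{equation}
\end{proposition}

We first construct $\hat g$ as a metric of constant scalar curvature,
and then prove that it minimizes.

\subsection{The constant scalar curvature equation}

The linearized Yamabe equation at $g$ may have a kernel. We remove this
obstruction by coupling the amplitude of the oscillation to the
conformal factor. Let $S=e^{\Delta_g}$ be the heat operator at time
one, and set
$$
P=-c_n\Delta_g-(p-1)\tau+\Lambda S^2 .
$$
Since $\tau\le Y_S$, we can fix $\Lambda=\Lambda(n)$ so that $P\ge1$
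on $L^2$. By elliptic regularity, $P^{-1}$ is bounded from $W^{-1,2n}$
to $W^{1,2n}$ and from $C^{s+}$ to $C^{(s+2)+}$.

For $\varphi\in W^{1,2n}(M,\mathbb C)$ put
\begin{equation}\label{feedback}
w=1+\varphi,\qquad b=-\frac\Lambda tS^2\varphi,\qquad
a=\sqrt{t(1+b)},\qquad \gamma=\gamma(g,a,\lambda),
\end{equation}
whenever $|\varphi|,|b|\le1/2$. Lemma~\ref{expansion} gives
$R_\gamma=\tau-t-tb+E$. Thus the equation
\begin{equation}\label{csc-equation}
L_\gamma w=(\tau-t)w^p
\end{equation}
is equivalent to $\varphi=\mathcal T(\varphi):=P^{-1}(N-E)$, where
\begin{align*}
N={}&c_n(\Delta_\gamma-\Delta_g)\varphi
+(\tau-t)\bigl(w^p-w-(p-1)\varphi\bigr)\\
&-(p-1)t\varphi-(E-tb)\varphi .
\end{align*}
We use the norm
$$
\|\varphi\|_*=\lambda^{3/4}t^{-1/2}\|\varphi\|_{W^{1,2n}}
+\lambda^{1/2}t^{-1}\|S\varphi\|_2 .
$$

\begin{lemma}\label{construction}
For large $\lambda$, the map $\mathcal T$ has a unique fixed point
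with $\|\varphi\|_*\le1/2$. It is real and smooth. Let $\hat g$ be the
unit-volume rescaling of $w^{4/(n-2)}\gamma$. Then $\hat g$ is
continuous in $(g,\sigma,\lambda)$, satisfies \eqref{two-norms}, and
has constant scalar curvature $\tau-t+O(t\lambda^{-1/4})$.
If $J=dv_{\hat g}/dv_g$ and $s\ge\sigma-3/4$ is an integer, then
\begin{equation}\label{weak-closeness}
\Bigl|\int_M(J-1)\psi\Bigr|
+\Bigl|\int_M\langle J\hat g^{-1}-g^{-1},\xi\rangle\Bigr|
\le Ct\lambda^{-1/4}\bigl(\|\psi\|_{C^{s+}}+\|\xi\|_{C^{s+}}\bigr).
\end{equation}
\end{lemma}

\begin{proof}
On the ball $\|\varphi\|_*<1$, Sobolev embedding and the smoothing
property of $S$ give
\begin{equation}\label{ball-bounds}
\|\varphi\|_\infty\le C\sqrt t\,\lambda^{-3/4},\qquad
|b|_m\le C_m\lambda^{-1/2}.
\end{equation}
These constants do not depend on $\sigma$. For large $\lambda$ the map
$\mathcal T$ is therefore defined and holomorphic on this ball, and
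$|a|_m\le C_m\sqrt t$. Lemma~\ref{expansion} gives
$|H|\le C\sqrt t/\lambda$ and $|E|\le C\sqrt t$. The first term of $N$
is in divergence form. Hence
\begin{equation}\label{N-bound}
\|N\|_{W^{-1,2n}}+\|E_2\|_{W^{-1,2n}}\le Ct\lambda^{-3/4},\qquad
\|E_1\|_{W^{-1,2n}}\le C\sqrt t\,\lambda^{-1}.
\end{equation}
Apply \eqref{E-bounds} with $m\ge\sigma+1$ to the test functions
$P^{-1}S\psi$, where $\|\psi\|_2=1$. This gives
$\|SP^{-1}E_1\|_2\le Ct\lambda^{-1}$. Together with \eqref{N-bound},
it proves
$$
\|\mathcal T(\varphi)\|_*\le C\lambda^{-1/4}.
$$
Take $\lambda$ so large that the right side is at most $1/8$. By
Cauchy's estimate, $\mathcal T$ has Lipschitz constant at most $1/4$
on the closed ball of radius $1/2$. It preserves real functions, so
its unique fixed point is real. The metric $\gamma$ is smooth, and
\eqref{csc-equation} shows that $w$ is smooth.

For fixed $\varphi$, both $\mathcal T(\varphi)$ and $\|\varphi\|_*$
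are continuous in the parameters. The uniform contraction estimate
gives continuity of the fixed point in $W^{1,2n}$. Then $b$ and
$\gamma$ are continuous in $C^\infty$, and so is $w$ by elliptic
regularity.

For $s\ge\sigma-3/4$, equations \eqref{H-bounds}, \eqref{E-bounds}
and \eqref{N-bound} yield
\begin{align*}
\Bigl|\int_M\langle H,\xi\rangle\Bigr|
&\le C\sqrt t\,\lambda^{-s-1}\|\xi\|_{C^s}
\le Ct\lambda^{-1/4}\|\xi\|_{C^s},\\
\Bigl|\int_M\varphi\psi\Bigr|
&=\Bigl|\int_M(N-E)P^{-1}\psi\Bigr|
\le C\bigl(t\lambda^{-3/4}+\sqrt t\,\lambda^{-s-2}\bigr)\|\psi\|_{C^{s+}}
\le Ct\lambda^{-3/4}\|\psi\|_{C^{s+}} .
\end{align*}
Before the volume is normalized, the two quantities in
\eqref{weak-closeness} are
$$
w^q-1=q\varphi+O(t\lambda^{-3/2}),\qquad
w^2\gamma^{-1}-g^{-1}=(2\varphi-H)g^{-1}+O(t\lambda^{-3/2}).
$$
In particular the volume is $1+O(t\lambda^{-3/4})$. This proves
\eqref{weak-closeness} and the formula for $R_{\hat g}$.

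If $2\le s\le\sigma+3/4$, then
$\|H\|_{C^{s+}}\le C\lambda^{s+1/8-\sigma-1}\le C\lambda^{-1/8}$.
Thus $R_\gamma-\tau\to0$ in $C^{(s-2)+}$. Since $\varphi\to0$ in
$C^{0,1/2}$, Schauder estimates for \eqref{csc-equation} give
$\varphi\to0$ in $C^{s+}$. This is the first assertion of
\eqref{two-norms}. For the second, Lemma~\ref{expansion} gives
$\|H\|_{C^1}\ge C^{-1}\lambda^{-\sigma}$ and
$\|H\|_\infty\le C\lambda^{-\sigma-1}$. By interpolation,
$$
\|H\|_{C^m}\ge C^{-1}\|H\|_{C^1}^m\|H\|_\infty^{1-m}
\ge C^{-1}\lambda^{m-\sigma-1}.
$$
As $ge^H=J^{-2/n}\hat g$, a bound for $\hat g$ in $C^m$ would bound
$H$ in $C^m$. This is impossible when $m\ge\sigma+2$.
\end{proof}

\subsection{Concentration near the round sphere}

Let $g_0$ be a round metric of volume one. The next two lemmas compare
the decrease of the Yamabe constant near $[g_0]$ with the decrease
available to a concentrated function. The first is the classical
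second variation in a transverse trace-free gauge; compare
\cite{FM77,Sch89}.

\begin{lemma}\label{slice}
Let $g_j\to g_0$ smoothly, and fix $m\ge3$. For large $j$ there are
diffeomorphisms $\psi_j\to\mathrm{id}$ in $C^{m+1}$ and trace-free
tensors $h_j\to0$ in $C^m$ such that
$$
[\psi_j^*g_j]=[g_0e^{h_j}],\qquad
Y[g_j]\le Y_S-C^{-1}\|h_j\|_{H^1}^2 .
$$
\end{lemma}

\begin{proof}
For a small vector field $X$ and a metric $g$ near $g_0$, write
$[(\exp X)^*g]=[g_0e^h]$ with $\tr h=0$. The map
$(X,g)\mapsto\diver h$ is $C^1$ from $C^{(m+1)+}\times C^{m+3}$ to
$C^{(m-1)+}$. Its values are orthogonal to the conformal Killing
fields. Its derivative in $X$ at $(0,g_0)$ is the divergence of the
trace-free Lie derivative. This operator is elliptic and self-adjoint,
and its kernel consists of the conformal Killing fields. The implicit
function theorem gives $\psi_j$ and $h_j$ with $\diver h_j=0$.

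Let $K$ be the sectional curvature of $g_0$. For a trace-free and
divergence-free $h$, commuting derivatives gives
$\int\nabla_lh_{ik}\nabla_kh_{il}=-nK\int|h|^2$. Integrating
\eqref{curvature-formula} and using \eqref{quadratic-term}, we obtain
$$
\int_MR_{g_0e^h}\,dv_{g_0}
=Y_S-\frac14\int_M\bigl(|\nabla h|^2+2K|h|^2\bigr)\,dv_{g_0}
+O\bigl(\|h\|_\infty\|h\|_{H^1}^2\bigr).
$$
The left side is an upper bound for $Y[g_0e^h]$.
\end{proof}

\begin{lemma}\label{concentrated-energy}
Let $\gamma_j=g_0e^{k_j}$, where $k_j\in C^2$ is trace-free and
$\eta_j=\|k_j\|_{C^1}\to0$. Suppose that $0\le u_j\in H^1$,
$\|u_j\|_q=1$, and
$$
\liminf_{j\to\infty}\int_{B_{\epsilon_j}(x_j)}u_j^q\,dv_{g_0}>0,
\qquad \epsilon_j\longrightarrow0 .
$$
Then $Q_{\gamma_j,R_{\gamma_j}}(u_j)\ge Y_S-C\eta_j^2\epsilon_j$ for
large $j$.
\end{lemma}

\begin{proof}
We omit the index $j$ and use the metric $g_0$ in all norms. There is
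a diffeomorphism which fixes $x$, has differential $e^{-k(x)/2}$ there,
and is $O(\eta)$ from the identity in $C^2$. Pull back
$u^{4/(n-2)}\gamma$ by it. This preserves the quotient and changes the
bounds $\eta$ and $\epsilon$ by at most fixed factors. We may thus
assume that $k(x)=0$, so that $|k|\le C\eta d$ with $d=d(x,\cdot)$.

Multiply \eqref{curvature-formula} by $u^2$ and integrate by parts.
Since $g_0$ is Einstein and $k$ is trace-free,
\begin{equation}\label{form-expansion}
Q_{\gamma,R_\gamma}(u)=Q_{g_0,Y_S}(u)+\ell(u)
+O\Bigl(\eta^2\int_M(u^2+d^2|\nabla u|^2)\Bigr),
\end{equation}
where
$$
\ell(u)=-\int_M\bigl(c_nk(\nabla u,\nabla u)
+2u\langle\diver k,\nabla u\rangle\bigr).
$$
We may assume that the left side of \eqref{form-expansion} is at most
$Y_S$. Then $u$ is bounded in $H^1$ and $Q_{g_0,Y_S}(u)\to Y_S$.
The stability theorem of Bianchi and Egnell \cite{BE91} gives a Sobolev
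extremal $U$ such that $\rho=u-U$ satisfies
\begin{equation}\label{bianchi-egnell}
Q_{g_0,Y_S}(u)\ge Y_S+C^{-1}\|\rho\|_{H^1}^2 .
\end{equation}
In particular $\rho\to0$ in $H^1$, and $U>0$.

Let $x'$ and $\epsilon'$ be the center and scale of $U$, and put
$d'=d(x',\cdot)$. The explicit formula for the extremals gives
$$
U+(\epsilon'+d')|\nabla U|
\le C(\epsilon')^{(n-2)/2}(\epsilon'+d')^{2-n}.
$$
The function $U^q$ has a fixed positive amount of mass in a ball of
radius $C\epsilon$ about $x$. Hence $\epsilon'+d(x,x')\le C\epsilon$.
For every $n\ge3$ it follows that
$$
\int_M\bigl(U^2+(d+d')^2|\nabla U|^2\bigr)\le C\epsilon .
$$

The metric $U^{4/(n-2)}g_0$ is Einstein, and $\ell(U)$ is the first
variation of its total scalar curvature in a trace-free direction.
Therefore $\ell(U)=0$. Hardy's inequality
$\|\rho/d'\|_2\le C\|\rho\|_{H^1}$ now gives
\begin{align*}
|\ell(u)|&\le C\eta\int_M\bigl((d|\nabla U|+U)|\nabla\rho|
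+|\rho||\nabla U|\bigr)+C\eta\|\rho\|_{H^1}^2\\
&\le C\eta\sqrt\epsilon\,\|\rho\|_{H^1}+C\eta\|\rho\|_{H^1}^2 .
\end{align*}
The error in \eqref{form-expansion} is at most
$C\eta^2(\epsilon+\|\rho\|_{H^1}^2)$. The assertion follows from
\eqref{bianchi-egnell} and Young's inequality.
\end{proof}

\subsection{The minimizing property}

\begin{proof}[Proof of Proposition \ref{strict-family}]
By Lemmas \ref{characterization} and \ref{construction}, it remains to
show that
$$
\kappa(\hat g)\ge\tau':=\tau-t/2
$$
for large $\lambda$, locally uniformly in $(g,\sigma)$. Suppose that
this fails along a sequence with $(g,\sigma)\to(g_0,\sigma_0)$ and
$\lambda\to\infty$. We omit the sequence index. Fix an integer $s\ge2$
with $|s-\sigma_0|\le1/2$. Then $\hat g\to g_0$ in $C^{s+}$, and
\eqref{weak-closeness} holds. Continuity of $\kappa$ gives
$\tau'\to R_{g_0}=\kappa(g_0)>0$.

Our assumption says that $\inf Q_{\hat g,\tau'}<\tau'<Y_S$. There is
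therefore a nonconstant smooth positive minimizer $u$. Normalize it by
$\int_Mu^q\,dv_g=1$, and put $A=\max u\ge1$. It solves
\begin{equation}\label{competitor}
-c_n\Delta_{\hat g}u+\tau'u=\nu u^p,\qquad 0<\nu\le R_{g_0}+o(1).
\end{equation}
Use \eqref{entropy} for both metrics. Since $g\in\cY$ and
$Q_{\hat g,\tau'}(u)<\tau'$, we have
$$
c_n\int_M|\nabla u|_g^2\,dv_g\ge\tau\int_M\Phi(u)\,dv_g,\qquad
c_n\int_M|\nabla u|_{\hat g}^2\,dv_{\hat g}
<\tau'\int_M\Phi(u)\,dv_{\hat g}.
$$
Subtracting, and applying \eqref{phi-bounds} and
\eqref{weak-closeness}, we find
\begin{equation}\label{comparison}
t\,\|u-1\|_2^2\le Ct\lambda^{-1/4}
\bigl(\|\Phi(u)\|_{C^{s+}}+\|du\otimes du\|_{C^{s+}}\bigr).
\end{equation}

We next bound the right side. Below, $D$ denotes exponents depending
only on $n$ and $s$. The Green kernel of $-c_n\Delta_{\hat g}+\tau'$
has a uniform positive lower bound. Integration of \eqref{competitor}
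gives $\nu\int u^p\,dv_{\hat g}=\tau'\int u\,dv_{\hat g}$.
Consequently
$$
u\ge C^{-1}\int_Mu\ge C^{-1}A^{-p},\qquad
|\nu-\tau'|=\tau'\,\frac{|\int(u-u^p)\,dv_{\hat g}|}
{\int u^p\,dv_{\hat g}}\le CA^D\|u-1\|_2 .
$$
Elliptic estimates for \eqref{competitor} give
$\|u\|_{C^{(s+1)+}}\le CA^D$. Now write the equation as
$$
-c_n\Delta_{\hat g}(u-1)=(\nu-\tau')u^p+\tau'\,\frac{u^p-u}{u-1}\,(u-1).
$$
The functions $(z^p-z)/(z-1)$ and $\Phi(z)/(z-1)^2$ are smooth for
$z>0$. On the range of $u$, each of their derivatives is bounded by a
power of $A$. The Schauder estimate gives
$$
\|u-1\|_{C^{(s+1)+}}\le CA^D\|u-1\|_{C^{(s-1)+}} .
$$
Interpolation with $L^2$ improves this to
$\|u-1\|_{C^{(s+1)+}}\le CA^D\|u-1\|_2$. The parenthesis in
\eqref{comparison} is thus at most $CA^D\|u-1\|_2^2$. As $u$ is
nonconstant, $\lambda^{1/4}\le CA^D$. For some $\delta_0>0$ this says
\begin{equation}\label{small-scale}
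\epsilon:=A^{-2/(n-2)}\le Ct^{\delta_0}.
\end{equation}

Rescale $u/A$ by the factor $\epsilon$ at a maximum point $x$.
A subsequence converges locally to a finite-energy solution of
$-c_n\Delta V=\nu_0V^p$ on $\mathbb R^n$, with $V(0)=1$,
$\int V^q\le1$ and $\nu_0\le R_{g_0}$. The sharp Sobolev inequality
gives $\nu_0\ge Y_S$. Hence $g_0$ is round. The same convergence shows
that $u^q$ has a fixed positive amount of mass in $B_\epsilon(x)$.

Fix $0<\delta<\min\{\delta_0,1\}$. Apply Lemma~\ref{slice} to the
sequence $g$, with $m$ so large that interpolation gives
$\|h\|_{C^1}\le C\|h\|_{H^1}^{1-\delta}$. Since $[\hat g]=[ge^H]$,
we have
$$
[\psi^*\hat g]=[g_0e^k],\qquad \tr k=0,\qquad
\|k\|_{C^1}\le C\bigl(\|h\|_{C^1}+\sqrt t\bigr).
$$
Lemma~\ref{concentrated-energy} applies to the unit-volume rescaling
of $\psi^*(u^{4/(n-2)}\hat g)$. Using $R_{\hat g}\le\tau'$ and
$\tau=Y[g]$, we obtain
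$$
Y_S-C\epsilon\bigl(\|h\|_{C^1}^2+t\bigr)
\le Q_{\hat g,R_{\hat g}}(u)<\tau'
\le Y_S-C^{-1}\|h\|_{H^1}^2-\frac t2 .
$$
With $Z=\|h\|_{H^1}^2+t$, this gives $Z\le C\epsilon Z^{1-\delta}$.
Therefore $\epsilon\ge C^{-1}Z^\delta\ge C^{-1}t^\delta$, which
contradicts \eqref{small-scale}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main-deformation}]
Choose a continuous function $\lambda_*(g,\sigma)\ge\sigma$ on
$\cY\times[2,\infty)$ beyond which Proposition~\ref{strict-family}
applies and $R_{\hat g}<R_g$. Put $\Theta_0(g)=g$ and
$$
\Theta_r(g)=\hat g\bigl(g,\sigma,\lambda_*(g,\sigma)\bigr),
\qquad \sigma=2/r,\quad 0<r\le1 .
$$
Only continuity at $r=0$ needs proof. Let $g_j\to g$ and $r_j\to0$
with $r_j>0$. Then $\sigma_j,\lambda_j\to\infty$. The constants in
\eqref{ball-bounds} are independent of $\sigma$, so $\varphi_j\to0$
uniformly and $b_j\to0$ smoothly. For each fixed $m$,
$$
\|H_j\|_{C^m}\le C_m\lambda_j^{m-1-\sigma_j}\longrightarrow0 .
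$$
Hence $\gamma_j\to g$ smoothly. Elliptic estimates for
\eqref{csc-equation} give $w_j\to1$ smoothly, and so
$\Theta_{r_j}(g_j)\to g$.
\end{proof}

\section{The homotopy type}\label{homotopy-section}

For a positive function $u$, write $\langle u,\gamma\rangle$ for the
unit-volume rescaling of $u^{4/(n-2)}\gamma$. Its scalar curvature is
$\|u\|_{L^q(\gamma)}^{p-1}\,u^{-p}L_\gamma u$.

\begin{proof}[Proof of Theorem \ref{main-levels}]
Lemma~\ref{characterization} gives $\cY_\tau\subset\cR_\tau$.
Since $\cY_\tau$ is open in $\cY$, there is a continuous function
$r_0:\cY_\tau\to(0,1]$ with $\Theta_r(g)\in\cY_\tau$ for
$r\le r_0(g)$. The homotopy $\Theta_{r\,r_0(g)}(g)$, $0\le r\le1$,
carries $\cY_\tau$ into $\cY^*_\tau$ and preserves $\cY^*_\tau$.
The first inclusion is therefore a homotopy equivalence.

We now construct a homotopy inverse of $\cY^*_\tau\subset\cR_\tau$.
For $g\in\cR_\tau$ put
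$$
\mu(g)=\min\{\min_MR_g,\kappa(g)\},\qquad
\theta(g)=\max\Bigl\{\mu(g)-1,\frac{\mu(g)+\tau}2\Bigr\}.
$$
These functions are continuous, and $\tau<\theta(g)<\mu(g)$. Set
$$
a_g=\sqrt{R_g-\theta(g)},\qquad
\gamma_r=\gamma(g,ra_g,\lambda)\quad(0\le r\le1).
$$
Let $w_r$ be the function associated with $\gamma_r$ in
Proposition~\ref{high-frequency}(i). The limiting potential
$R_g-r^2a_g^2$ is at least $\theta(g)$, and it equals
$\theta(g)<\kappa(g)$ at $r=1$.

Proposition~\ref{high-frequency} and Lemma~\ref{kappa-continuity} give
a continuous threshold $\lambda'(g)$ with the following properties.
For $\lambda\ge\lambda'(g)$, the class $[\gamma_1]$ contains a strict
Yamabe metric $F_\lambda(g)=u^{4/(n-2)}\gamma_1$, and the paths
\begin{equation}\label{two-paths}
r\longmapsto\langle w_r,\gamma_r\rangle,\qquad
r\longmapsto\langle(1-r)w_1+ru,\gamma_1\rangle
\end{equation}
lie in $\cR_\tau$. Indeed, as $\lambda\to\infty$ these metrics tend
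uniformly to $g$. Their scalar curvatures tend uniformly to
$R_g-r^2a_g^2$ and to $\theta(g)$, respectively. The sequential form
of the proposition makes this locally uniform in $g$ and uniform in
$r$.

By Lemma~\ref{characterization}, $F(g)=F_{\lambda'(g)}(g)$ defines a
continuous map $\cR_\tau\to\cY^*_\tau$. Since $\gamma_0=g$ and $w_0=1$,
the paths \eqref{two-paths} give a homotopy from the identity to $F$
in $\cR_\tau$.

If $g\in\cY^*_\tau$, then $R_g-r^2a_g^2$ is a constant in
$(\tau,\kappa(g))$ for every $r\in[0,1]$.
Proposition~\ref{high-frequency}(ii) gives a continuous function
$\lambda''\ge\lambda'$ on $\cY^*_\tau$ such that, for
$\lambda=\lambda''(g)$, every class $[\gamma_r]$ contains an element
of $\cY^*_\tau$. First increase $\lambda$ from $\lambda'(g)$ to
$\lambda''(g)$ with $r=1$. Then decrease $r$ to zero. Taking the strict
Yamabe metric in each class gives a homotopy in $\cY^*_\tau$ from the
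restriction of $F$ to the identity. Thus both inclusions are homotopy
equivalences.

For the last assertion, suppose that $R_g\ge\tau$ and
$\kappa(g)\ge\tau$. Apply Proposition~\ref{high-frequency}(ii) with
$a=(R_g-\tau+\delta)^{1/2}$, and then let $\delta\downarrow0$.
This gives the required Yamabe metrics. Conversely, let Yamabe metrics
$g_j$ converge uniformly to $g\in\cR$, with $R_{g_j}\to\tau$. Then
$\kappa(g)=\lim\kappa(g_j)\ge\tau$. A lower bound for scalar curvature
passes to a smooth uniform limit, by Gromov's theorem
\cite{Gro14,Bam16}. Hence $R_g\ge\tau$.
\end{proof}

\section{The topological type}\label{hilbert-section}

We use three results on absolute neighborhood retracts (ANRs). All
spaces in them are separable and metrizable.
\begin{enumerate}
\item[(a)] Suppose that for every open cover of $X$ there is a homotopy
from the identity to a map factoring through an ANR, with each track
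contained in a member of the cover. Then $X$ is an ANR
(Hanner \cite{Han51}).
\item[(b)] Let $X$ be a nonempty, completely metrizable, contractible
ANR. Suppose that, for every open cover and every sequence of maps
$f_k:K_k\to X$ from compact metric spaces, there are maps
$f_k':K_k\to X$ with two properties. Each pair $f_k(x),f_k'(x)$ lies in
a member of the cover, and the sets $f_k'(K_k)$ are pairwise disjoint
and form a locally finite family. Then $X$ is homeomorphic to $\ell^2$
(Toru\'nczyk \cite{Tor81,Tor85}).
\item[(c)] Homotopy equivalent manifolds modeled on $\ell^2$ are
homeomorphic (Henderson \cite{Hen70}).
\end{enumerate}
An open subset of an infinite-dimensional separable Fr\'echet space is
an ANR. It is a manifold modeled on $\ell^2$ by the Anderson--Kadec
theorem; see \cite{Tor81}.

\begin{proof}[Proof of Theorem \ref{main-topology}]
The space $\cR_{-\infty}=\cR$ is contractible, by linear interpolation
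followed by rescaling. The space $\cR_0$ consists of the unit-volume
elements of $\cP$, and it is a deformation retract of $\cP$.
Theorem~\ref{main-levels} shows that $\cY$ is contractible and that
$\cY_0\subset\cP$ is a homotopy equivalence.

By Lemma~\ref{characterization}, $\cY$ is a closed subset of the open
cone of metrics in a separable Fr\'echet space. It is therefore
separable and completely metrizable. The same lemma shows that $\cY^*$
is an ANR. Given an open cover of $\cY$, there is a continuous
$r_0:\cY\to(0,1]$ such that each track
$\{\Theta_r(g):0\le r\le r_0(g)\}$ lies in a member of the cover.
Its endpoint belongs to $\cY^*$. By (a), $\cY$ is an ANR.

We verify the hypothesis of (b). Using a fixed background metric,
define
$$
d(g,g')=\sum_{m=0}^\infty2^{-m}\min\{1,\|g-g'\|_{C^m}\}.
$$
For an open cover $\mathcal U$ of $\cY$ set
$$
\varepsilon(g)=\frac14\min\Bigl\{1,\
\sup_{U\in\mathcal U}d(g,\cY\setminus U)\Bigr\},\qquad
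\sigma(g)=3-\log_2\varepsilon(g).
$$
The function $\varepsilon$ is positive and $\frac14$-Lipschitz. The
closed ball of radius $\varepsilon(g)$ about $g$ lies in a member of
$\mathcal U$, and $\sum_{m>\sigma(g)}2^{-m}\le\varepsilon(g)/4$.

Given maps $f_k:K_k\to\cY$, put
$$
f_k'(x)=\hat g(g,\sigma(g),\lambda_k),\qquad g=f_k(x).
$$
By compactness of $K_k$ and Proposition~\ref{strict-family}, this is a
continuous map into $\cY$ when the constant $\lambda_k$ is large.
By \eqref{two-norms} we may also require, for all $x\in K_k$,
\begin{equation}\label{discrete-choice}
d(f_k'(x),g)\le\varepsilon(g),\qquad
\|f_k'(x)\|_{C^{\lceil\sigma(g)\rceil+2}}\ge k .
\end{equation}
Choose the $\lambda_k$ successively. The earlier images are compact,
and hence bounded in every $C^m$. Since $\sigma$ is bounded on
$f_k(K_k)$, increasing $\lambda_k$ makes $f_k'(K_k)$ disjoint from them.

Suppose that these images do not form a locally finite family. Then
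$f_k'(x_k)\to g_\infty\in\cY$ along a sequence $k\to\infty$. The first
inequality in \eqref{discrete-choice} gives
$\varepsilon(f_k'(x_k))\le\frac54\varepsilon(f_k(x_k))$. Thus
$\sigma(f_k(x_k))$ is bounded. The second inequality then makes
$f_k'(x_k)$ unbounded in one fixed $C^m$, contrary to its convergence.

By (b), $\cY$ is homeomorphic to $\ell^2$. Its open subset $\cY_0$ and
the space $\cP$ are homotopy equivalent manifolds modeled on $\ell^2$.
They are homeomorphic by (c).
\end{proof}

\begin{proof}[Proof of Corollary \ref{main-corollary}]
By Lemma~\ref{characterization}, the classes in question form an open
set homeomorphic to $\cY^*$. This space is contractible by
Theorem~\ref{main-levels} with $\tau=-\infty$. On a closed orientable
three-manifold, $\cP$ is empty or contractible by the theorem of Bamler
and Kleiner \cite{BK19}. In the second case,
Theorem~\ref{main-topology} and (c) show that $\cY_0$ is homeomorphic
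to $\ell^2$.
\end{proof}

\end{document}
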